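\documentclass[11pt, reqno]{amsart}
\usepackage{amsmath, amsthm, amssymb}
\usepackage[breaklinks]{hyperref}

\newtheorem{thm}{Theorem}[section]
\newtheorem{lmm}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{prop}[thm]{Proposition}

\newcommand{\ee}{\mathbb{E}}
\newcommand{\pp}{\mathbb{P}}
\newcommand{\rr}{\mathbb{R}}
\newcommand{\zz}{\mathbb{Z}}
\newcommand{\cc}{\mathcal{C}}
\newcommand{\cm}{\mathcal{M}}
\newcommand{\cp}{\mathcal{P}}
\newcommand{\cv}{\mathcal{V}}
\newcommand{\var}{\mathrm{Var}}
\newcommand{\ve}{\varepsilon}
\numberwithin{equation}{section}

\begin{document}

\title{Roughness and superconcentration in nonlinear surface growth}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Most growth rules for random surfaces cannot be written as a maximum or a sum over paths. For such rules, the best general bound on the variance of the height has been $t/\log t$. This article proves three results that need no path representation. First, every monotone elliptic rule on $\rr^d$ with additive Gaussian noise has roughness exponent at most $1/2$. This covers the kicked KPZ equation with a smooth Lipschitz nonlinearity, convex or not. Second, for a general monotone rule, roughness exponent $1/2$ forces the variance to be $O(te^{-c\sqrt{\log t}})$, and any smaller roughness exponent forces a power saving. Third, the variance in Chatterjee's restricted solid-on-solid model is of order $\sqrt{t}$ in dimension one and at most polylogarithmic in all higher dimensions. The last result rests on a Brascamp--Lieb inequality for uniformly random Lipschitz functions on $\zz^d$, which shows that the hammock model of Brascamp, Lieb and Lebowitz is localized when $d\ge 3$.
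\end{abstract}

\maketitle

\section{Introduction and results}\label{intro}

Let $f(t,x)$ be the height of a growing random surface at time $t$ above the point $x$. Its fluctuations are described by two exponents. The \emph{growth exponent} $\beta$ says that $\var(f(t,x))$ is about $t^{2\beta}$. The \emph{roughness exponent} $\alpha$ says that at large times $f(t,x)-f(t,y)$ is about $|x-y|^\alpha$. For local growth rules that preserve the order of surfaces, one expects $\alpha\le 1/2$ and $\beta<1/2$ in every dimension, unless the heights at different sites do not interact.

Chatterjee~\cite{chatterjee} studied this question for all monotone rules on $\zz^d$ that commute with vertical shifts and are Lipschitz functions of a Gaussian noise. He showed that superconcentration, meaning $\var(f(t,x))=o(t)$, is equivalent to a weak bound on the height difference between two fixed sites. In his examples this gives $\var(f(t,x))\le Ct/\log t$. The logarithm comes from hypercontractivity, as in the work of Benjamini, Kalai and Schramm~\cite{bks} on first-passage percolation.

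The logarithmic barrier was recently broken for rotationally invariant first-passage percolation by Basu, Sidoravicius and Sly~\cite{bss}; see also Armstrong and Bou-Rabee~\cite{abr}. These proofs cut a geodesic into pieces and treat each piece as a smaller copy of the problem. A general growth rule is neither convex nor concave in the heights, and has no geodesics. We know of no general bound better than $t/\log t$ for such rules, nor of a general bound on their roughness exponent.

This article is about rules of that kind. Theorem~\ref{varthm} turns roughness bounds into variance bounds that beat every power of the logarithm. Theorem~\ref{roughthm} proves $\alpha\le 1/2$ for all elliptic rules in the continuum. Theorem~\ref{rsosthm} treats the restricted solid-on-solid (RSOS) model, the one named example of~\cite{chatterjee} without a path representation, and replaces $t/\log t$ by a power of $\log t$ when $d\ge 2$. It is deduced from Theorem~\ref{hammockthm}, on the localization of random Lipschitz functions. The general results are stated in this section and the examples in Section~\ref{examples}. The proofs follow.

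\subsection{A class of growth models}\label{defsec}
Let $X$ be $\zz^d$ or $\rr^d$. Let $\cc$ be the space of continuous functions $\psi:X\to\rr$ with $\psi(x)=o(|x|)$ at infinity, normed by $\sup_x|\psi(x)|/(1+|x|)$. Write $\tau_b$ for translation by $b\in X$, and $\|\cdot\|_q$ for the $L^q$ norm of a random variable.

A \emph{noise} is a translation invariant random field $W$ on $X$ whose restrictions to disjoint sets are independent. Examples are i.i.d.~variables on $\zz^d$, white noise, and Poisson processes. Given i.i.d.~noises $W_1,W_2,\ldots$ and a measurable rule $\Phi$ with values in $\cc$, let
\begin{equation}\label{evolve}
f(0,\cdot)\equiv 0,\qquad f(t+1,\cdot)=\Phi(f(t,\cdot),W_{t+1}).
\end{equation}
We often write $f(t)$ for $f(t,\cdot)$. Fix a constant $L\ge 3$. For $g\ge 0$, let
\[
\cm g(x):=\sup\biggl\{\int g\,dP:\ P\text{ is a probability measure with }\int e^{|y-x|}P(dy)\le L\biggr\}.
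\]
We make three assumptions.
\begin{itemize}
\item \emph{Homogeneity.} $\Phi(\tau_b\psi,\tau_bW)=\tau_b\Phi(\psi,W)$ for all $b\in X$.
\item \emph{Contraction.} $|\Phi(\psi,W)-\Phi(\psi',W)|\le\cm|\psi-\psi'|$ pointwise.
\item \emph{Local noise.} The value $\Phi(\psi,W)(x)$ depends on $W$ only within distance $L$ of $x$. Moreover, $|\Phi(\psi,W)-\Phi(\psi,W')|\le Z(W)+Z(W')$ pointwise, where $Z(W)$ is a stationary field with $\|\sup_{|x|\le1}Z(W)(x)\|_q\le Lq$ for all $q\ge1$.
\end{itemize}
Contraction holds for any rule of finite range that is monotone and commutes with adding constants. In particular, all models in the class of~\cite{chatterjee} are included. The noise need not be Gaussian, and the rule need not be continuous in it.

\subsection{From roughness to fluctuations}
We will say that $f$ has \emph{roughness at most $\alpha$} if, for all $t\ge0$, $x,y\in X$ and $q\ge1$,
\begin{equation}\label{rough}
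\|f(t,x)-f(t,y)\|_q\le Lq\,|x-y|^\alpha.
\end{equation}

\begin{thm}\label{varthm}
Let $f$ be as in Subsection~\ref{defsec}, with roughness at most $\alpha\in(0,1/2]$. There are positive constants $C$ and $c$, depending only on $d$, $L$ and $\alpha$, such that the following hold for all $t\ge1$ and $x\in X$.
\begin{enumerate}
\item[$(1)$] If $\alpha=1/2$, then $\var(f(t,x))\le Ct\,e^{-c\sqrt{\log t}}$.
\item[$(2)$] If $\alpha<1/2$, then $\var(f(t,x))\le Ct^{1-c}$.
\end{enumerate}
\end{thm}

The proof is in Section~\ref{varproof}, and does not use hypercontractivity. Cut time into blocks. The variance can be additive over the blocks only if the height is nearly a sum of functions of single blocks. The roughness bound makes these functions nearly translation invariant. One can then bias all of them by altering the noise at a few scattered places. But by the contraction property, alterations at distant places do not add up. So the additive part is negligible, and the variance loses a constant factor on each scale. Averaging over translations comes from~\cite{bks}, and accumulating a gain over scales is also the strategy of~\cite{bss}. The alterations are made with Marton's sequential coupling~\cite{marton}.

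\subsection{A universal roughness bound}\label{ellsec}
Now let $X=\rr^d$. Let $W_t$ be white noises, let $k$ be smooth and compactly supported, and put $z_t:=k*W_t$. Consider rules of the form
\[
f(t+1)=\Phi_0(f(t))+z_{t+1},
\]
where $\Phi_0:\cc\to\cc$ commutes with translations. We will call the rule \emph{elliptic} if there are probability measures $P_\psi(x,\cdot)$, weakly continuous in $(\psi,x)$, such that
\begin{equation}\label{deriv}
\Phi_0(\psi+g)(x)-\Phi_0(\psi)(x)=\int_0^1\int g(y)\,P_{\psi+\theta g}(x,dy)\,d\theta
\end{equation}
for all $\psi,g\in\cc$, and
\begin{equation}\label{ell}
\int e^{|y-x|}P_\psi(x,dy)\le L,\qquad P_\psi(x,dy)\ge L^{-1}1_{\{|y-x|\le1\}}\,dy.
\end{equation}
Condition~\eqref{deriv} is the differentiable form of monotonicity and equivariance under vertical shifts. The lower bound in~\eqref{ell} says that nearby heights interact. No convexity is assumed.

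\begin{thm}\label{roughthm}
For an elliptic rule, there is a constant $C$, depending only on $d$, $k$ and $L$, such that for all $t\ge0$, $x,y\in\rr^d$ and $\lambda\in\rr$,
\[
\ee\bigl(e^{\lambda(f(t,x)-f(t,y))}\bigr)\le e^{C\lambda^2|x-y|}.
\]
Consequently, $\var(f(t,x))\le C'te^{-c\sqrt{\log t}}$ for all $t\ge1$, where $C'$ and $c>0$ depend only on $d$, $k$ and $L$.
\end{thm}

The exponent $1/2$ cannot be lowered, since it is attained by linear rules in $d=1$. The theorem is proved in Section~\ref{roughproof}. The proof combines the random walk representation of derivatives from~\cite{chatterjee} with a cancellation that Gu and Quastel~\cite{gq} found for the KPZ equation with white noise: two polymers become exchangeable once they meet. Our observation is that this needs only the Markov property of the linearized equation, and so survives for any nonlinearity in any dimension.

Two things are not achieved here. We do not obtain a power saving when $\alpha=1/2$. We also do not prove Theorem~\ref{roughthm} on the lattice, since its proof differentiates with respect to translations.

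\section{Examples}\label{examples}

\subsection{The KPZ equation with a general nonlinearity}
In the derivation of Kardar, Parisi and Zhang~\cite{kpz}, a surface grows at a rate $H(\nabla f)$ that depends on its slope, and $H$ is then replaced by a quadratic. Only in the quadratic case does the Cole--Hopf transform turn the equation into a polymer model. We keep $H$ general, and keep the strength of the noise fixed.

Let $H:\rr^d\to\rr$ be a $C^2$ function with bounded first and second derivatives, and let $z_t$ be as in Subsection~\ref{ellsec}. Start from $f(0,x)=p\cdot x$, where $p\in\rr^d$. Between integer times, let
\[
\partial_tf=\Delta f+H(\nabla f),
\]
and at each integer time $t\ge1$ add $z_t$ to $f$.

\begin{thm}\label{kpzthm}
There are positive constants $C$ and $c$, depending only on $d$, $k$ and $\sup|\nabla H|$, such that the following hold for every slope $p$.
\begin{enumerate}
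\item[$(1)$] For all integers $t\ge0$, $x,y\in\rr^d$ and $\lambda\in\rr$,
\[
\ee\bigl(e^{\lambda(f(t,x)-f(t,y)-p\cdot(x-y))}\bigr)\le e^{C\lambda^2|x-y|}.
\]
\item[$(2)$] For all integers $t\ge1$ and $x\in\rr^d$, $\var(f(t,x))\le Cte^{-c\sqrt{\log t}}$.
\item[$(3)$] The Markov chain $f(t,\cdot)-f(t,0)$ has an invariant law with stationary increments that satisfies the bound in $(1)$.
\end{enumerate}
\end{thm}

This is proved in Section~\ref{kpzproof}. In the language of homogenization, the third claim says that correctors exist for every slope, and grow at most like $|x|^{1/2}$.

\subsection{The RSOS model}
The following variant of the model of Kim and Kosterlitz~\cite{kk} was introduced in~\cite{chatterjee}. Start from $f(0,\cdot)\equiv0$ on $\zz^d$. Update the even and the odd sites alternately, beginning with the even sites. When $x$ is updated, its new height is chosen uniformly and independently from
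\[
\bigl[\max_{y\sim x}f(t,y)-1,\ \min_{y\sim x}f(t,y)+1\bigr],
\]
where $y\sim x$ means that $y$ is a neighbor of $x$. The bound proved in~\cite{chatterjee} is $\var(f(t,x))\le Ct/\log t$. For the original model with Poisson clocks, which behaves differently, see Sudijono~\cite{sudijono}.

\begin{thm}\label{rsosthm}
There are positive constants $C$ and $c$, depending only on $d$, such that the following hold for all $t\ge2$ and $x\in\zz^d$.
\begin{enumerate}
\item[$(1)$] If $d=1$, then $c\sqrt t\le\var(f(t,x))\le C\sqrt t$.
\item[$(2)$] If $d=2$, then $\var(f(t,x))\le C(\log t)^3$.
\item[$(3)$] If $d\ge3$, then $\var(f(t,x))\le C(\log t)^{4/d}$.
\end{enumerate}
\end{thm}

Thus this variant does not have the KPZ exponents. We expect that the correct orders in $(2)$ and $(3)$ are $\log t$ and $1$. We prove upper bounds of these orders only for the surface started in equilibrium (Proposition~\ref{eqprop}). The proofs are in Section~\ref{rsosproof}.

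\subsection{Random Lipschitz functions}
Let $\Lambda\subset\zz^d$ be finite and nonempty. Let $\cp\subset\rr^\Lambda$ be the polytope of functions $\eta:\zz^d\to\rr$ that vanish outside $\Lambda$ and satisfy $|\eta(x)-\eta(y)|\le1$ whenever $x\sim y$. The uniform distribution on $\cp$ is invariant under the RSOS updates of the sites of $\Lambda$. It is known as the \emph{hammock model}, and the question of the size of its fluctuations goes back to Brascamp, Lieb and Lebowitz~\cite{bll}.

Mi\l o\'s and Peled~\cite{milospeled} proved a logarithmic lower bound for the variance on the two-dimensional torus. For upper bounds, the classical Brascamp--Lieb inequality is useless, because the potential is flat wherever it is finite. The upper bounds of Magazinov and Peled~\cite{magazinovpeled}, Dario~\cite{dario} and Sellke~\cite{sellke} apply to various degenerate potentials, but not to this one. We know of no earlier proof of the following theorem. Let $G_\Lambda$ be the inverse of the graph Laplacian of $\Lambda$ with zero boundary condition.

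\begin{thm}\label{hammockthm}
Let $\eta$ be uniformly distributed on $\cp$. There is a constant $C$, depending only on $d$, such that for every $a:\Lambda\to\rr$,
\[
\var\biggl(\sum_{x\in\Lambda}a(x)\eta(x)\biggr)\le C\sum_{x,y\in\Lambda}a(x)G_\Lambda(x,y)a(y).
\]
In particular, $\var(\eta(x))$ is bounded uniformly in $\Lambda$ and $x$ if $d\ge3$, and is $O(\log(2+\operatorname{diam}\Lambda))$ if $d=2$.
\end{thm}

The proof is in Section~\ref{hammockproof}. It starts from the Helffer--Sj\"ostrand representation~\cite{hs,ns}, which on a polytope produces a vector field tangent to the boundary. The new step is to show that each facet of $\cp$ has capacity bounded away from zero. For this we use a deformation with a controlled Jacobian, in the spirit of~\cite{milospeled}, and a theorem of Cohen-Alloro and Peled~\cite{cap} on nearly extremal edges.

\section{Proof of Theorem \ref{varthm}}\label{varproof}
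In this section, $C$ denotes constants that depend only on $d$, $L$ and $\alpha$. Let $\ee_s$ and $\var_s$ denote conditional expectation and variance given $W_1,\ldots,W_s$. Note that the law of the process is invariant under spatial translations.

Fix an integer $q$, larger than a sufficiently large constant. Fix an integer $r_0\ge q$ and a window of times $[t_0,t_0+T]$ with $r_0\le T\le e^qr_0$. All times below lie in this window. Define
\[
\varpi_s(x):=1+\frac{|x|+L(s-t_0)}{T},\qquad \|g\|_{(s)}:=\sup_{x\in X}\frac{|g(x)|}{\varpi_s(x)}.
\]
These norms are within a factor $1+L$ of each other. When constants do not matter, we write $\varpi$ and $\|\cdot\|_*$ for their values at $s=t_0$. The two basic quantities are
\begin{align*}
\Sigma(s,r)&:=\|f(s+r)-\ee_sf(s+r)\|_{(s+r)},\\
\cv(s,r)&:=\sup_U\var_s\bigl(U(f(s+r))\bigr),
\end{align*}
where $U$ ranges over the functions on $\cc$ that are $1$-Lipschitz for $\|\cdot\|_{(s+r)}$. Clearly $\cv(s,r)\le\ee_s(\Sigma(s,r)^2)$. Let
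\[
v(r):=\max_s\|\cv(s,r)\|_{q/2},\qquad m(r):=\max_s\|\Sigma(s,r)\|_q^2,
\]
so that $v(r)\le m(r)$. We will show that $v$ grows more slowly than linearly, while $m$ stays within a factor $Cq^2$ of the bound for $v$.

\begin{lmm}\label{basic}
The following hold.
\begin{enumerate}
\item[(a)] For fixed noise, the map $f(s)\mapsto f(s+1)$ is $1$-Lipschitz from $\|\cdot\|_{(s)}$ to $\|\cdot\|_{(s+1)}$.
\item[(b)] There is an integer $C_0\ge L$, depending only on $L$, such that for $g\ge0$ and $0\le i\le n$,
\[
\cm^ig(x)\le\sup_{|y-x|\le C_0n}g(y)+Ce^{-n}\|g\|_*\varpi(x).
\]
\item[(c)] For $b\ge r_0$, let $\Omega_b(s):=\bigl\|\sup_{|y|\le b}|f(s,\cdot+y)-f(s,\cdot)|\bigr\|_*$. Then $\|\Omega_b(s)\|_q\le Cqb^\alpha$.
\item[(d)] The $L^q$ norm of $\|Z(W)\|_*$ is at most $CqT^{d/q}$. Also, $\|\Sigma(s,r)\|_q\le CqrT^{d/q}$.
\item[(e)] $m(r)\le C\max_s\|f(s+r,0)-\ee_sf(s+r,0)\|_q^2+Cq^2r_0^{2\alpha}$.
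\end{enumerate}
\end{lmm}
\begin{proof}
The operator $\cm$ is monotone and sublinear, and fixes constants. Since $\cm\varpi_s\le\varpi_{s+1}$, we get (a). For (b), bound $g(y)$ by the supremum over the ball plus $C\|g\|_*\varpi(x)e^{|y-x|-C_0n/2}$. Then use the fact that $\cm$ multiplies the function $e^{|\cdot-x|}$ by at most $L$.

If $Y$ is a stationary field and $1\le r\le T$, then covering $X$ by balls of radius $r$ and summing $q$th moments shows that
\begin{equation}\label{cover}
\bigl\|\,\|Y\|_*\bigr\|_q\le C(T/r)^{d/q}\,\bigl\|\sup_{|x|\le r}|Y(x)|\bigr\|_q.
\end{equation}
By~\eqref{rough} and Kolmogorov's chaining argument, the oscillation of $f(s)$ over a ball of radius $b$ has $L^q$ norm at most $Cqb^\alpha$. Claims (c) and (e) follow from this and~\eqref{cover} with $r=r_0$, because $(T/r_0)^{d/q}\le e^d$. The first part of (d) is~\eqref{cover} with $r=1$. For the second, resample the noise at the $r$ times after $s$, one time after another, and use (a).
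\end{proof}

Fix $r\ge r_0$ and an integer $K$ with $Kr\le T$. Given a starting time $s$, let $s_j:=s+jr$. The $j$th \emph{block} is $Y_j:=(W_{s_{j-1}+1},\ldots,W_{s_j})$. Write $\Sigma_j:=\Sigma(s_{j-1},r)$ and $\cv_j:=\cv(s_{j-1},r)$.

\begin{lmm}\label{martlmm}
We have $m(Kr)\le Cq^2\bigl(Kv(r)+m(r)+r_0^{2\alpha}\bigr)$.
\end{lmm}
\begin{proof}
Consider the martingale $\ee_{s_j}f(s_K,0)$, $0\le j\le K$. By Lemma~\ref{basic}(a), its $j$th term is a $C$-Lipschitz function of $f(s_j)$. Hence its $j$th increment $d_j$ satisfies $\ee_{s_{j-1}}(d_j^2)\le C\cv_j$ and $\|d_j\|_q\le C\|\Sigma_j\|_q$. The Burkholder--Rosenthal inequality~\cite{hitczenko} says that
\[
\Bigl\|\sum_jd_j\Bigr\|_q\le Cq\Bigl(\Bigl\|\sum_j\ee_{s_{j-1}}(d_j^2)\Bigr\|_{q/2}^{1/2}+\bigl\|\max_j|d_j|\bigr\|_q\Bigr).
\]
Since $K^{1/q}\le e$, the square of the right side is at most $Cq^2(Kv(r)+m(r))$. Now apply Lemma~\ref{basic}(e).
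\end{proof}

The next proposition is the heart of the proof. Let $N:=q^9$ and $M:=N^{14}$.

\begin{prop}\label{keyprop}
If $K$ is a multiple of $N$ and $K\ge M$, then
\[
v(Kr)\le\tfrac12Kv(r)+CN^{-1/4}K(1+m(r))+Cq^2(Mr)^{2\alpha}.
\]
\end{prop}

We prepare for its proof. Fix $s$ and a function $U$ that is $1$-Lipschitz for $\|\cdot\|_{(s_K)}$, and let $F:=U(f(s_K))$. Until the last step of the proof, we condition on $W_1,\ldots,W_s$. Thus $\ee$, $\pp$, $\var$ and all $L^p$ norms are conditional, and $F$ is a function of the independent blocks $Y_1,\ldots,Y_K$.

Let $\rho:=C_0r$. Divide $X$ into the \emph{slabs} $\{x:i\rho\le x_1<(i+1)\rho\}$, $i\in\zz$. Let $\tau$ be translation by one slab in the first coordinate direction. For a function $g$ of one or more blocks, define
\[
\bar g:=\frac1{2M+1}\sum_{|i|\le M}g\circ\tau^i.
\]
Split $\{1,\ldots,K\}$ into \emph{groups} of $N$ consecutive indices. For a group $J$, define
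\begin{align*}
\sigma_J&:=\Bigl(1+\frac1N\sum_{j\in J}\ee(\Sigma_j^4)\Bigr)^{1/4}.
\end{align*}
The following lemma says that biasing the blocks of a group in a nearly translation invariant way moves $F$ by much less than $\sqrt N\sigma_J$.

\begin{lmm}\label{sparse}
Let $J$ be a group. For $j\in J$, let $g_j$ be a function of $Y_j$ with mean zero and $|g_j|\le1/2$. Then
\[
\biggl|\ee\biggl(F\prod_{j\in J}(1+\bar g_j)\biggr)-\ee(F)\biggr|\le CN^{1/4}\sigma_J.
\]
\end{lmm}
\begin{proof}
We first couple $Y_j$ with a block $Y_j'$ of density $1+g_j$ relative to the law of $Y_j$. Enumerate the slabs, and let $D_i$ be the increment, at slab $i$, of the Doob martingale of $g_j$ obtained by revealing the slabs in order. Generate both blocks slab by slab, using at each step a maximal coupling of the two conditional laws. The probability that they differ in slab $i$ is then $\frac12\ee|D_i|\le\|D_i\|_2$, and $\sum_i\|D_i\|_2^2\le1$.

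Now translate both blocks by the same uniformly random power $\tau^i$, $|i|\le M$. This does not change the law of $Y_j$, and gives $Y_j'$ the density $1+\bar g_j$. Do all this independently for each $j\in J$. Say that $(j,i)$ is \emph{marked} if $Y_j$ and $Y'_j$ differ in slab $i$, and let $\theta_{j,i}$ be the probability of this event. By the Cauchy--Schwarz inequality,
\[
\sum_i\theta_{j,i}^2\le1,\qquad \sup_i\theta_{j,i}\le M^{-1/2}.
\]
Let $B$ be the event that there are three marked pairs with distinct values of $j$ whose slab indices are within $3N$ of each other. In the expected number of such triples, bound one of the three probabilities by $M^{-1/2}$ and apply Cauchy--Schwarz to the other two. This gives
\begin{equation}\label{badprob}
\pp(B)\le CN^5M^{-1/2}=CN^{-2}.
\end{equation}

Let $f'$ be the surface obtained by using $Y_j'$ in place of $Y_j$ for $j\in J$. Let $n:=\max J$ and $w:=f'(s_n)-f(s_n)$. By Lemma~\ref{basic}(a), it suffices to show that $\ee\|w\|_*\le CN^{1/4}\sigma_J$.

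For $j\in J$, run the \emph{original} surface $f(s_{j-1})$ through $Y_j$ and through $Y_j'$, and let $\beta_j$ be the absolute value of the difference of the results. By contraction and the sublinearity of $\cm$,
\begin{equation}\label{wbound}
|w|\le\sum_{j\in J}\cm^{(n-j)r}\beta_j.
\end{equation}
Let $\beta^*:=\max_{j\in J}\|\beta_j\|_*$. The pair $(Y_j,Y_j')$ is independent of $f(s_{j-1})$, and $Y_j'$ has density at most $3/2$. Comparing each of the two results with $\ee_{s_{j-1}}f(s_j)$, we see that $\ee\|\beta_j\|_*^4\le C\ee(\Sigma_j^4)$. Therefore
\begin{equation}\label{betabound}
\|\beta^*\|_4\le CN^{1/4}\sigma_J.
\end{equation}

Let $Z^*$ be the sum of $\|Z(W)\|_*$ over all the noises $W$ in the blocks $Y_j$ and $Y'_j$, $j\in J$. By Lemma~\ref{basic}(d) and the bound $T^{d/q}\le Cr$, we have $\ee(Z^*)\le CNqr^2$. Suppose that no slab within distance $2\rho$ of a point $y$ is marked for block $j$. Then the local noise assumption and Lemma~\ref{basic}(b) give $\beta_j(y)\le Ce^{-r}Z^*\varpi(y)$.

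Now apply Lemma~\ref{basic}(b) to~\eqref{wbound}, with radius $C_0Nr=N\rho$. Outside the event $B$, for every $x$ there are at most two values of $j$ with a marked slab within distance $(N+2)\rho$ of $x$. Also, $\varpi(y)\le C\varpi(x)$ when $|y-x|\le N\rho$. Thus, outside $B$,
\[
\|w\|_*\le C\beta^*+CNe^{-r}(\beta^*+Z^*).
\]
On $B$ we use the bound $\|w\|_*\le CN\beta^*$, which follows from~\eqref{wbound}. Since $r\ge q$ and $N=q^9$, the quantity $N^2qr^2e^{-r}$ is bounded. Taking expectations and using~\eqref{badprob} and~\eqref{betabound} completes the proof.
\end{proof}

Let $F_j:=\ee(F|Y_j)-\ee(F)$. For a group $J$, let
\[
a_J^2:=\sum_{j\in J}\|F_j\|_2^2,\qquad e_J^2:=\sum_{j\in J}\|F_j-\bar F_j\|_2^2.
\]

\begin{lmm}\label{additive}
For every group $J$, we have $a_J^2\le C(e_J^2+N^{3/4}\sigma_J^2)$.
\end{lmm}
\begin{proof}
We drop the subscript $J$, and assume, as we may, that $a^2\ge N^{3/4}\sigma^2$. Resampling block $j$ changes $F$ by at most $\Sigma_j$ plus an identically distributed variable. Hence $\|F_j\|_4\le2\|\Sigma_j\|_4$.

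Truncate $F_j$ at the levels $\pm a/4$, subtract the mean, and divide by $a$. Call the result $g_j$. Then $|g_j|\le1/2$ and $\sum_{j\in J}\|g_j\|_2^2\le1$. Moreover, since $N$ is large,
\[
\sum_{j\in J}\|F_j-ag_j\|_2^2\le\frac{16}{a^2}\sum_{j\in J}\ee(F_j^4)\le\frac{256N\sigma^4}{a^2}\le\frac{a^2}4.
\]
The averaging operator is self-adjoint, and so
\begin{equation}\label{linear}
\sum_{j\in J}\ee(F\bar g_j)=\sum_{j\in J}\ee(\bar F_jg_j)\ge\frac a2-e.
\end{equation}
Let $\ve:=N^{-1/8}$, and write
\[
\prod_{j\in J}(1+\ve\bar g_j)=1+\ve\sum_{j\in J}\bar g_j+Q.
\]
By independence, $\ee(Q)=0$ and $\ee(Q^2)\le\exp(\ve^2)-1-\ve^2\le\ve^4$. Given the blocks outside $J$, the variance of $F$ is on average at most $\sum_{j\in J}\ee(\cv_j)\le N\sigma^2$, by the Efron--Stein inequality. Thus $|\ee(FQ)|\le\ve^2\sqrt N\sigma$. Lemma~\ref{sparse}, applied to the functions $\ve g_j$, and~\eqref{linear} now give
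\[
\ve\Bigl(\frac a2-e\Bigr)\le CN^{1/4}\sigma+\ve^2\sqrt N\sigma.
\]
That is, $a\le2e+CN^{3/8}\sigma$.
\end{proof}

\begin{proof}[Proof of Proposition \ref{keyprop}]
In the Hoeffding decomposition of $F$ over the blocks, a component that depends on $n$ blocks is counted $n$ times in the Efron--Stein sum. Therefore
\[
2\var(F)\le\sum_{j=1}^K\ee\bigl(\var(F|(Y_i)_{i\ne j})\bigr)+\sum_{j=1}^K\|F_j\|_2^2.
\]
Given the other blocks, $F$ is a $1$-Lipschitz function of $f(s_j)$. So the $j$th term of the first sum is at most $\ee(\cv_j)$. The second sum is $\sum_Ja_J^2$.

By homogeneity, translating all $K$ blocks by a vector is the same as translating $f(s)$ by its negative, evolving, and translating the result back. Since $M\rho\le C_0T$, translations of length at most $M\rho$ change the norms by a bounded factor. It follows that
\[
|F-\bar F|\le C\bigl(\Omega_{M\rho}(s)+\Omega_{M\rho}(s_K)\bigr).
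\]
The functions $F_j-\bar F_j$ are the components of degree one of $F-\bar F$. Hence $\sum_Je_J^2\le\|F-\bar F\|_2^2$. Combining these facts with Lemma~\ref{additive}, and taking the supremum over $U$, we get
\begin{align*}
\cv(s,Kr)&\le\frac12\sum_{j=1}^K\ee_s(\cv_j)+CN^{3/4}\sum_J\sigma_J^2\\
&\qquad+C\,\ee_s\bigl(\Omega_{M\rho}(s)^2+\Omega_{M\rho}(s_K)^2\bigr).
\end{align*}
Finally, take unconditional $L^{q/2}$ norms. There are $K/N$ groups, and $\|\sigma_J^2\|_{q/2}\le1+m(r)$. Lemma~\ref{basic}(c) bounds the last term.
\end{proof}

\begin{cor}\label{step}
There are constants $C_1\ge 1$ and $C_2$ with the following property. Let $K$ be as in Proposition~\ref{keyprop}, and let $u\ge r_0^{2\alpha}$. Suppose that
\begin{equation}\label{hyp}
v(r)\le u,\qquad m(r)\le C_1q^2u,
\end{equation}
and that $Ku\ge C_2q^2(Mr)^{2\alpha}$. Then~\eqref{hyp} also holds with $Kr$ in place of $r$ and $\frac34Ku$ in place of $u$.
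\end{cor}
\begin{proof}
Take $C_1$ to be four times the constant in Lemma~\ref{martlmm}. Since $K\ge C_1q^2$, that lemma gives the bound on $m(Kr)$. In Proposition~\ref{keyprop}, the second term on the right is at most $Ku/8$ because $N^{1/4}=q^{9/4}$ and $q$ is large. The third is at most $Ku/8$ if $C_2$ is large.
\end{proof}

\begin{proof}[Proof of Theorem \ref{varthm}]
For the first claim, we may assume that $t$ is large. Take the window $[0,t]$ and $q=r_0=\lceil\log t\rceil$. By Lemma~\ref{basic}(d), \eqref{hyp} holds for $r_0$ with $u_0=Cq^4$. Define
\[
K_i:=2^iq^{130},\qquad r_{i+1}:=K_ir_i,\qquad u_{i+1}:=\tfrac34K_iu_i.
\]
Then $u_i/r_i=(3/4)^iu_0/r_0\ge(3/4)^i$. Since $q^2M=q^{128}$, Corollary~\ref{step} applies at every step for which $r_{i+1}\le t$. Let $n:=\lfloor\frac13\sqrt{\log t}\rfloor$. For large $t$, we have $r_n\le t^{1/4}$. Split $[0,t]$ into blocks of length $r_n$ and one shorter block, and decompose $f(t,0)$ into martingale differences accordingly. Using Lemma~\ref{basic}(d) for the short block, we get
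\[
\var(f(t,0))\le C\frac t{r_n}v(r_n)+Cq^2r_n^2\le Ctq^3(3/4)^n+Cq^2\sqrt t.
\]
This proves the first claim.

For the second claim, $q$ will be a large constant. Define
\[
S(r):=\sup_{s\ge0}\|f(s+r,0)-\ee_sf(s+r,0)\|_q^2,
\]
which is finite by Lemma~\ref{basic}(d). Let $K:=M=q^{126}$ and $n:=\lfloor(q-1)/\log K\rfloor$. Take any window $[t_0,t_0+T]$ with $T$ large, and let $r_0:=\lfloor T/K^n\rfloor$, so that $T\le e^qr_0$. By Lemma~\ref{basic}(e), \eqref{hyp} holds for $r_0$ with
\[
u_0=C\bigl(S(r_0)+q^2T^{2\alpha}\bigr).
\]
Since $Mr\le T$ at each step, Corollary~\ref{step} can be applied $n$ times. This gives $m(K^nr_0)\le C_1q^2(3K/4)^nu_0$.

The window is longer than $K^nr_0$ by fewer than $K^n$ steps. Place these at its beginning. By Lemma~\ref{basic}(a) and (d), they contribute at most $CqK^nT^{d/q}$ to the $L^q$ norm of $f(t_0+T,0)-\ee_{t_0}f(t_0+T,0)$. As $t_0$ is arbitrary and $K^n\le T/r_0$, we obtain
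\[
\frac{S(T)}T\le Cq^2(3/4)^n\,\frac{S(r_0)}{r_0}+C(q)\bigl(T^{2\alpha-1}+T^{2d/q-1}\bigr).
\]
Fix $q\ge4d$ so large that $Cq^2(3/4)^n\le1/2$. The ratio $T/r_0$ is then bounded, and $\alpha<1/2$. Iterating the last display shows that $S(T)\le CT^{1-c}$. Since $\var(f(t,0))\le S(t)$, this completes the proof.
\end{proof}

\section{Proof of Theorem \ref{roughthm}}\label{roughproof}
In this section, constants depend only on $d$, $k$ and $L$. Let $R(u-u'):=\ee(z_1(u)z_1(u'))$. This function is smooth, even and compactly supported.

Fix $t\ge1$. Given the noise, let $(S_s)_{1\le s\le t}$ be the Markov chain that starts from $S_t=x$, runs backwards in time, and moves from $S_s$ to $S_{s-1}$ with law $P_{f(s-1)}(S_s,\cdot)$. Let $\mu^x_s$ be the law of $S_s$ given the noise. By~\eqref{deriv} and the chain rule, the derivative of $f(t,x)$ with respect to $(z_1,\ldots,z_t)$ in the direction $(g_1,\ldots,g_t)$ is
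\begin{equation}\label{walk}
\sum_{s=1}^t\int g_s\,d\mu_s^x.
\end{equation}
This is the continuum form of the representation in~\cite[Section 3]{chatterjee}. The measures $\mu_s^x$ are weakly continuous functions of the noise. Define the vector
\[
\Gamma(x,y):=\sum_{s=1}^t\iint\nabla R(u-u')\,\mu_s^x(du)\,\mu_s^y(du').
\]
The sum has $t$ terms, but the next lemma shows that almost all of it cancels.

\begin{lmm}\label{cancel}
For all $t$, $x$, $y$, and every realization of the noise, $|\Gamma(x,y)|\le C$.
\end{lmm}
\begin{proof}
Fix the noise. Let $S$ and $S'$ be independent copies of the chain, started from $x$ and $y$. Then $\Gamma(x,y)$ is the expectation of $\sum_s\nabla R(S_s-S_s')$.

Suppose that $|S_s-S'_s|\le1$. By~\eqref{ell}, both transition laws dominate $L^{-1}$ times Lebesgue measure on the ball of radius $1/2$ around the midpoint of $S_s$ and $S_s'$. We can therefore generate the next step so that, with a fixed probability $c>0$, the two new positions are independent and uniform in this ball. When this happens, say that the walks \emph{meet}.

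Condition on the history up to the first meeting. The two positions that it produces are exchangeable, and both walks then use the same transition kernels. So the pair $(S_s,S'_s)$ is exchangeable at every remaining time. Since $\nabla R$ is odd, these times contribute zero.

Before the first meeting, only the times at which $S_s-S'_s$ lies in the support of $R$ contribute. From any such position, \eqref{ell} shows that with probability at least $c'>0$ the walks move towards each other and meet within $C$ steps, unless time runs out first. Hence the expected number of such times before the first meeting is bounded.
\end{proof}

\begin{proof}[Proof of Theorem \ref{roughthm}]
Fix $x$ and $\lambda$, and define
\[
\chi(y):=\ee\bigl(e^{\lambda(f(t,x)-f(t,y))}\bigr).
\]
Regard $\Psi_1:=e^{\lambda f(t,x)}$ and $\Psi_2:=e^{-\lambda f(t,y)}$ as functions of $z=(z_1,\ldots,z_t)$. Since $f(t,x)$ is a Lipschitz function on $\cc^t$, Fernique's theorem shows that they have moments of all orders. The initial condition is flat, and so
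\[
\chi(y+b)=\ee\bigl(\Psi_1(z)\Psi_2(\tau_bz)\bigr),\qquad\text{where }(\tau_bz)_s(u)=z_s(u+b).
\]
Let $z'$ and $z''$ be independent copies of $z$. For $\theta\in[0,1]$, let
\[
z^\theta:=\sqrt{1-\theta}\,z'+\sqrt\theta\,z'',\qquad \tilde z^\theta:=\sqrt{1-\theta}\,z'+\sqrt\theta\,\tau_bz''.
\]
Both have the law of $z$, and the covariance of $z_s^\theta(u)$ and $\tilde z_s^\theta(u')$ is $(1-\theta)R(u-u')+\theta R(u-u'-b)$. By~\eqref{walk} and the Gaussian interpolation formula,
\begin{align*}
\chi(y+b)-\chi(y)&=\lambda^2\int_0^1\ee\biggl[\Psi_1(z^\theta)\Psi_2(\tilde z^\theta)\\
&\qquad\times\sum_{s=1}^t\iint\bigl(R(u-u')-R(u-u'-b)\bigr)\mu_s^x(du)\,\tilde\mu_s^y(du')\biggr]d\theta.
\end{align*}
Here $\mu^x_s$ is computed with the noise $z^\theta$, and $\tilde\mu^y_s$ with $\tilde z^\theta$. As $b\to0$, $\tilde z^\theta\to z^\theta$ in $\cc^t$. By continuity and uniform integrability, $\chi$ is differentiable, with
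\[
\nabla\chi(y)=\lambda^2\,\ee\bigl(e^{\lambda(f(t,x)-f(t,y))}\,\Gamma(x,y)\bigr).
\]
Lemma~\ref{cancel} gives $|\nabla\chi|\le C\lambda^2\chi$. Since $\chi(x)=1$, the first claim follows.

In particular, $\|f(t,x)-f(t,y)\|_q\le C\sqrt{q|x-y|}$. After $L$ is increased if necessary, the rule satisfies the assumptions of Subsection~\ref{defsec} with $Z(W)=|k*W|$, and has roughness at most $1/2$. The second claim now follows from Theorem~\ref{varthm}.
\end{proof}

\section{Proof of Theorem \ref{kpzthm}}\label{kpzproof}
Subtracting $p\cdot x$ from $f$ replaces $H$ by $H(p+\cdot)$, and does not change $\sup|\nabla H|$. So we may assume that $p=0$. Let $\Phi_0$ be the time-one map of the equation $\partial_tu=\Delta u+H(\nabla u)$ on $\cc$. Its linearization around a solution $u$ is
\[
\partial_tw=\Delta w+\nabla H(\nabla u)\cdot\nabla w.
\]
Let $P_\psi(x,\cdot)$ be the time-one fundamental solution of this equation, where $u$ starts from $\psi$. It is the transition law of a Brownian motion with a drift bounded by $\sup|\nabla H|$. Aronson's Gaussian upper and lower bounds~\cite{aronson} give~\eqref{ell}. By interior parabolic regularity, $\nabla u$ depends continuously on $\psi$, locally uniformly at positive times. This gives the weak continuity of $P_\psi$ and the identity~\eqref{deriv}. Thus the rule is elliptic, and the first two claims follow from Theorem~\ref{roughthm}.

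The chain $f(t,\cdot)-f(t,0)$ is a Feller chain on $\cc$. By the first claim and chaining, its local H\"older norms of order $1/3$ are tight, and its supremum on the ball of radius $b$ has mean at most $C\sqrt b$, uniformly in $t$. Hence its laws are tight on $\cc$. Any limit of their Ces\`aro averages is invariant. It inherits stationary increments and the bound in the first claim.

\section{Proof of Theorem \ref{hammockthm}}\label{hammockproof}
In this section, $C$ and $c$ depend only on $d$, and $|\cdot|_1$ is the $\ell^1$ norm. Expectations refer to the uniform distribution on $\cp$. The symbols $\nabla$, $\nabla^2$ and $\Delta$ denote derivatives in $\rr^\Lambda$.

We use the following special case of a theorem of Cohen-Alloro and Peled~\cite[Theorem 1.1]{cap}. For any $0<\ve\le1/8$ and any $k$ distinct edges $\{x_i,y_i\}$,
\begin{equation}\label{cap}
\pp\bigl(|\eta(x_i)-\eta(y_i)|\ge1-\ve\text{ for all }i\le k\bigr)\le(C\ve)^{k/C}.
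\end{equation}
Fix $x_0\in\Lambda$, and define the random set
\[
D:=\{x\in\zz^d:|\eta(x)-\eta(x_0)|\ge|x-x_0|_1-5\}.
\]
It contains every site that can be forced to move when the heights near $x_0$ are changed by a bounded amount.

\begin{lmm}\label{taillmm}
We have $\ee(20^{|D|})\le C$.
\end{lmm}
\begin{proof}
Let $\delta(x):=|x-x_0|_1-\eta(x)+\eta(x_0)$ and $D^+:=\{x:\delta(x)\le5\}$. By the symmetry $\eta\mapsto-\eta$ and the Cauchy--Schwarz inequality, it suffices to show that $\pp(|D^+|=n)$ decays faster than any exponential, uniformly in $\Lambda$ and $x_0$.

The function $\delta$ is nonnegative, and does not decrease along an edge that leads away from $x_0$. So $D^+$ is closed under steps towards $x_0$. In particular, it is connected.

Suppose that $|D^+|=n$, and let $\ell:=\lfloor(n/2)^{1/d}/2\rfloor$. At least $n/2$ points $x\in D^+$ have a coordinate of $x-x_0$ that is at least $\ell$ in absolute value. So for one of the $2d$ coordinate directions, at least $n/4d$ points of $D^+$ lie at distance at least $\ell$ beyond $x_0$ in that direction. Join them to the coordinate hyperplane through $x_0$ by segments in this direction, keeping only the longest segment on each line. We obtain disjoint segments in $D^+$, each with at least $\ell$ edges, and with at least $n/4d$ edges in all.

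The increments of $\delta$ along a segment are nonnegative and add up to at most $5$. Hence at least half of them are at most $10/\ell$. Thus $D^+$ contains at least $n/8d$ edges along which $\eta$ changes by at least $1-10/\ell$. There are at most $C^n$ ways to choose a connected set of size $n$ containing $x_0$, together with a set of its edges. By~\eqref{cap}, for large $n$,
\[
\pp(|D^+|=n)\le C^n(Cn^{-1/d})^{cn}.\qedhere
\]
\end{proof}

Now fix a neighbor $y_0$ of $x_0$, which may lie outside $\Lambda$. Let $\mathcal F$ be the face of $\cp$ on which $\eta(x_0)-\eta(y_0)=1$. The following capacity bound is the main step. Its constant does not depend on the dimension of $\cp$.

\begin{lmm}\label{caplmm}
If $g\in H^1(\cp)$ has zero trace on $\mathcal F$, then $(\ee g)^2\le C\,\ee|\nabla g|^2$.
\end{lmm}
\begin{proof}
Let $A\subset\cp$ be the set where $\eta(y_0)=\min_{y\sim x_0}\eta(y)$. From a point of $A$, we reach $\mathcal F$ by raising $\eta(x_0)$ as far as possible. We will transport all of $\cp$ into $A$.

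Let $V$ consist of $x_0$ and its neighbors. Let $\zeta:=-\frac121_{\{y_0\}}$ if $y_0\in\Lambda$, and $\zeta:=\frac121_\Lambda$ otherwise. In either case $\zeta\in\cp$. Also, $\zeta(y)-\zeta(y_0)=1/2$ for every other neighbor $y$ of $x_0$, unless both $y$ and $y_0$ are outside $\Lambda$. The extremal Lipschitz extensions of $\zeta|_V$ are
\[
\zeta^+(x):=\min_{y\in V}(\zeta(y)+|x-y|_1),\qquad \zeta^-(x):=\max_{y\in V}(\zeta(y)-|x-y|_1).
\]
They agree with $\zeta$ on $V$, and satisfy
\begin{equation}\label{cones}
\zeta^-\le\zeta\le\zeta^+,\qquad \pm\zeta^\pm(x)\ge|x-x_0|_1-3/2.
\end{equation}
For $\eta\in\cp$, let $\kappa:=\operatorname{sgn}(\eta(x_0))(|\eta(x_0)|-3)^+$, and define
\[
\Pi\eta:=\max\{\kappa+\zeta^-,\min\{\eta,\kappa+\zeta^+\}\}.
\]
This function is $1$-Lipschitz. If $x\notin\Lambda$, then either $\kappa=0$ or $|\kappa|\le|x-x_0|_1-3$. In both cases~\eqref{cones} shows that $\Pi\eta(x)=0$. Thus $\Pi\eta\in\cp$. Since $|\kappa-\eta(x_0)|\le3$, \eqref{cones} also shows that $\Pi\eta=\eta$ outside $D$, and that $|\Pi\eta-\eta|\le5$ everywhere.

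For $0\le\theta\le9/10$, let $T_\theta\eta:=(1-\theta)\eta+\theta\,\Pi\eta$. This maps $\cp$ into itself, by convexity. The coordinate $T_\theta\eta(x_0)$ is a strictly increasing function of $\eta(x_0)$. Given $\eta(x_0)$, every other coordinate $T_\theta\eta(x)$ is a strictly increasing function of $\eta(x)$. These functions are piecewise linear with slopes $1$ or $1-\theta$, and the slope is $1$ if $x\notin D$. So $T_\theta$ is Lipschitz and injective, with Jacobian at least $10^{-|D|}$. By a change of variables,
\begin{equation}\label{jacobian}
\ee\bigl(10^{-|D|}\,\xi(T_\theta\eta)^2\bigr)\le\ee(\xi^2)\qquad\text{for every measurable }\xi.
\end{equation}
Let $T:=T_{9/10}$. On $V$ we have $\Pi\eta=\kappa+\zeta$. So if $y\ne y_0$ is a neighbor of $x_0$, then either $T\eta(y)=T\eta(y_0)=0$, or
\[
T\eta(y)-T\eta(y_0)\ge-\tfrac2{10}+\tfrac9{20}>0.
\]
Hence $T\eta\in A$.

Suppose first that $g$ is smooth, with no condition on $\mathcal F$. By the Cauchy--Schwarz inequality, \eqref{jacobian} and Lemma~\ref{taillmm},
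\begin{align*}
\ee|g(\eta)-g(T\eta)|&\le\int_0^{9/10}\ee\bigl(5\sqrt{|D|}\,|\nabla g|(T_\theta\eta)\bigr)\,d\theta\\
&\le5\bigl(\ee(|D|\,10^{|D|})\bigr)^{1/2}\bigl(\ee|\nabla g|^2\bigr)^{1/2}\le C\bigl(\ee|\nabla g|^2\bigr)^{1/2}.
\end{align*}
Given the other heights, $\eta(x_0)$ is uniform on an interval of length at most $2$. For $\eta\in A$, let $g^*(\eta)$ be the value of $g$ at the top of this interval, which is a point of $\mathcal F$. Put $g^*:=0$ outside $A$. Then on $A$,
\[
|g|\le|g^*|+2\,\ee\bigl(|\nabla g|\,\big|\,(\eta(x))_{x\ne x_0}\bigr).
\]
Applying~\eqref{jacobian} to the right side, we get a bound for $\ee|g(T\eta)|$. Altogether,
\[
\ee|g|\le C\bigl(\ee|\nabla g|^2\bigr)^{1/2}+C\|g^*\|_2.
\]
The last term is at most a constant, depending on $\Lambda$, times the $L^2$ norm of $g$ on $\mathcal F$. Smooth functions are dense in $H^1(\cp)$, and the trace is continuous. The lemma follows.
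\end{proof}

\begin{proof}[Proof of Theorem \ref{hammockthm}]
Let $F(\eta):=\sum_xa(x)\eta(x)$, which has mean zero by symmetry. Let $u$ solve $-\Delta u=F$ in $\cp$ with the Neumann boundary condition. Since $\cp$ is convex, $u\in H^2(\cp)$, and
\begin{equation}\label{reilly}
\ee\|\nabla^2u\|_{\mathrm{HS}}^2\le\ee(F^2),
\end{equation}
where $\|\cdot\|_{\mathrm{HS}}$ is the Hilbert--Schmidt norm. On a smooth convex domain this follows from two integrations by parts, because the boundary term has a sign. For $\cp$, approximate from outside by smooth symmetric convex domains and take a weak limit; see Grisvard~\cite[Sections 3.1 and 3.2]{grisvard}.

Let $h_x:=\partial u/\partial\eta(x)$ for $x\in\Lambda$, and $h_x:=0$ otherwise. Let $\bar h(x):=\ee(h_x)$. If $x\in\Lambda$ and $y\sim x$, the Neumann condition says that $h_x-h_y$ has zero trace on the face $\{\eta(x)-\eta(y)=1\}$. Summing the conclusion of Lemma~\ref{caplmm} over the edges, and using~\eqref{reilly}, we get
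\[
\sum_{\{x,y\}:\,x\sim y}(\bar h(x)-\bar h(y))^2\le C\sum_{x\in\Lambda}\ee|\nabla h_x|^2\le C\,\ee(F^2).
\]
On the other hand, an integration by parts and the Cauchy--Schwarz inequality give
\begin{align*}
\ee(F^2)&=\ee(\nabla F\cdot\nabla u)=\sum_xa(x)\bar h(x)\\
&\le\biggl(\sum_{x,y}a(x)G_\Lambda(x,y)a(y)\biggr)^{1/2}\biggl(\sum_{\{x,y\}:\,x\sim y}(\bar h(x)-\bar h(y))^2\biggr)^{1/2}.
\end{align*}
The last two displays prove the inequality. The remaining claims are the standard bounds on $G_\Lambda(x,x)$.
\end{proof}

\section{Proof of Theorem \ref{rsosthm}}\label{rsosproof}
In this section, constants depend only on $d$.

\begin{proof}[Proof of Theorem \ref{rsosthm}]
First let $d=1$. If $x$ is updated at time $t$, then
\[
f(t,x)=\tfrac12\bigl(f(t-1,x-1)+f(t-1,x+1)\bigr)+\xi_{t,x}.
\]
Given the past, the variables $\xi_{t,x}$ are independent. Each is uniform on a centered interval of half-length $1-|\Delta_{t,x}|/2$, where $\Delta_{t,x}:=f(t-1,x+1)-f(t-1,x-1)$. Let $p_n$ be the $n$-step law of simple random walk. Iterating the last display gives
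\[
f(t,x)=\sum_{s=1}^t\sum_yp_{t-s}(x-y)\,\xi_{s,y},
\]
which is a sum of uncorrelated terms. Since $\ee(\xi_{s,y}^2)\le1/3$, Parseval's identity shows that
\[
\ee(\Delta_{t,x}^2)\le\frac13\sum_{n\ge0}\frac1{2\pi}\int_{-\pi}^\pi4\sin^2\theta\,\cos^{2n}\theta\,d\theta=\frac43.
\]
It follows that $\ee(\xi_{t,x}^2)\ge\frac13(1-1/\sqrt3)^2$. So $\var(f(t,x))$ is comparable to $\sum_{n<t}\sum_yp_n(y)^2$, which is of order $\sqrt t$. A site that is not updated at time $t$ keeps its height from time $t-1$. This proves the first claim.

Now let $d\ge2$, and let $\Lambda$ be the $\ell^1$ ball of radius $t$ around $x$. Let $\eta_0$ be uniform on $\cp$, and let $\eta_s$ evolve by the RSOS updates at the sites of $\Lambda$. Each $\eta_s$ is uniform on $\cp$. Write the new height at an updated site as
\[
(1-U)\bigl(\max\text{ of the neighbors}-1\bigr)+U\bigl(\min\text{ of the neighbors}+1\bigr),
\]
with $U$ uniform on $[0,1]$, and use the same variables $U$ for $f$ and $\eta$. This map is $1$-Lipschitz in the supremum norm. By induction, $|f(s,y)-\eta_s(y)|\le\max|\eta_0|$ whenever $|y-x|_1\le t-s$. Hence
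\begin{equation}\label{maxbound}
\ee(f(t,x)^2)\le4\,\ee\bigl(\max_y\eta_0(y)^2\bigr).
\end{equation}
A linear functional $F$ of $\eta_0$ is symmetric and log-concave. By Borell's lemma~\cite{borell}, $\|F\|_q\le Cq\|F\|_2$ for $q\ge2$. So the maximum of $Ct^d$ such functionals has $L^2$ norm at most $C\log t$ times the largest of their standard deviations.

If $d=2$, Theorem~\ref{hammockthm} gives $\var(\eta_0(y))\le C\log t$, and the second claim follows from~\eqref{maxbound}. If $d\ge3$, take $b\ge1$. The height $\eta_0(y)$ is within $b$ of the average of $\eta_0$ over the $\ell^1$ ball of radius $b$ around $y$. Since $G_\Lambda(y,y')\le C(1+|y-y'|)^{2-d}$, Theorem~\ref{hammockthm} shows that this average has variance at most $Cb^{2-d}$. Thus
\[
\bigl\|\max|\eta_0|\bigr\|_2\le b+Cb^{1-d/2}\log t.
\]
Taking $b=1+(\log t)^{2/d}$ proves the third claim.
\end{proof}

In equilibrium, the extra logarithms can be removed.

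\begin{prop}\label{eqprop}
Let $\Lambda$ be any finite subset of $\zz^d$, and let $\eta_t$ be the stationary RSOS dynamics on $\cp$ defined as above. For all $t\ge2$ and $x\in\Lambda$, $\ee[(\eta_t(x)-\eta_0(x))^2]$ is at most $C\log t$ if $d=2$, and at most $C$ if $d\ge3$.
\end{prop}
\begin{proof}
The case $d\ge3$ is immediate from Theorem~\ref{hammockthm}. Let $d=2$, and let $A(\eta)$ be the average of $\eta$ over the odd sites within distance $\sqrt t$ of $x$. There is a unit flow from $x$ to the uniform distribution on these sites with energy at most $C\log t$. By Thomson's principle and Theorem~\ref{hammockthm},
\[
\ee[(\eta_0(x)-A(\eta_0))^2]\le C\log t,
\]
and the same bound holds at time $t$.

The heights at the odd sites, observed at even times, form a reversible Markov chain. Given the even heights, the odd heights before and after an update are independent across sites, with the same laws. Hence $\ee[(A(\eta_2)-A(\eta_0))^2]\le C/t$. For a stationary reversible chain, the spectral theorem shows that the mean square increment of a function over $n$ steps is at most $n$ times that over one step. Since $A$ does not change at odd times, $\ee[(A(\eta_t)-A(\eta_0))^2]\le C$. The triangle inequality completes the proof.
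\end{proof}

\begin{thebibliography}{99}

\bibitem{abr} S.~Armstrong and A.~Bou-Rabee. Fluctuation bounds for rotationally invariant first-passage percolation. arXiv:2610.42124, 2026.

\bibitem{aronson} D.~G. Aronson. Non-negative solutions of linear parabolic equations. \emph{Ann. Scuola Norm. Sup. Pisa}, 22:607--694, 1968.

\bibitem{bss} R.~Basu, V.~Sidoravicius and A.~Sly. Rotationally invariant first passage percolation: Breaking the $n/\log n$ variance barrier. arXiv:2604.01214, 2026.

\bibitem{bks} I.~Benjamini, G.~Kalai and O.~Schramm. First passage percolation has sublinear distance variance. \emph{Ann. Probab.}, 31:1970--1978, 2003.

\bibitem{borell} C.~Borell. Convex measures on locally convex spaces. \emph{Ark. Mat.}, 12:239--252, 1974.

\bibitem{bll} H.~J. Brascamp, E.~H. Lieb and J.~L. Lebowitz. The statistical mechanics of anharmonic lattices. \emph{Bull. Inst. Internat. Statist.}, 46:393--404, 1975.

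\bibitem{chatterjee} S.~Chatterjee. Superconcentration in surface growth. arXiv:2103.09199, 2021.

\bibitem{cap} O.~Cohen-Alloro and R.~Peled. Rarity of extremal edges in random surfaces and other theoretical applications of cluster algorithms. \emph{Ann. Appl. Probab.}, 30:2439--2464, 2020.

\bibitem{dario} P.~Dario. Upper bounds on the fluctuations for a class of degenerate convex $\nabla\phi$-interface models. \emph{ALEA Lat. Am. J. Probab. Math. Stat.}, 21, 2024.

\bibitem{grisvard} P.~Grisvard. \emph{Elliptic problems in nonsmooth domains}. Pitman, Boston, 1985.

\bibitem{gq} Y.~Gu and J.~Quastel. Integration by parts and invariant measure for KPZ. arXiv:2409.08465, 2024.

\bibitem{hs} B.~Helffer and J.~Sj\"ostrand. On the correlation for Kac-like models in the convex case. \emph{J. Statist. Phys.}, 74:349--409, 1994.

\bibitem{hitczenko} P.~Hitczenko. Best constants in martingale version of Rosenthal's inequality. \emph{Ann. Probab.}, 18:1656--1668, 1990.

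\bibitem{kpz} M.~Kardar, G.~Parisi and Y.-C. Zhang. Dynamic scaling of growing interfaces. \emph{Phys. Rev. Lett.}, 56:889--892, 1986.

\bibitem{kk} J.~M. Kim and J.~M. Kosterlitz. Growth in a restricted solid-on-solid model. \emph{Phys. Rev. Lett.}, 62:2289--2292, 1989.

\bibitem{magazinovpeled} A.~Magazinov and R.~Peled. Concentration inequalities for log-concave distributions with applications to random surface fluctuations. \emph{Ann. Probab.}, 50:735--770, 2022.

\bibitem{marton} K.~Marton. A measure concentration inequality for contracting Markov chains. \emph{Geom. Funct. Anal.}, 6:556--571, 1996.

\bibitem{milospeled} P.~Mi\l o\'s and R.~Peled. Delocalization of two-dimensional random surfaces with hard-core constraints. \emph{Comm. Math. Phys.}, 340:1--46, 2015.

\bibitem{ns} A.~Naddaf and T.~Spencer. On homogenization and scaling limit of some gradient perturbations of a massless free field. \emph{Comm. Math. Phys.}, 183:55--84, 1997.

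\bibitem{sellke} M.~Sellke. Localization of random surfaces with monotone potentials and an FKG-Gaussian correlation inequality. Preprint, 2024.

\bibitem{sudijono} T.~Sudijono. Fluctuation bounds for the restricted solid-on-solid model of surface growth. arXiv:2304.07160, 2023.

\end{thebibliography}

\end{document}
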